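\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\odd}{\textsf{Odd-Hole}}
\newcommand{\lng}{\textsf{Long-Hole}}
\newcommand{\dist}{\operatorname{dist}}

\title{Detecting Odd and Long Holes: Faster Recognition of\\ Perfect and Weakly Chordal Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \odd{} problem asks whether an $n$-vertex graph has an induced cycle of odd length at least five. By the Strong Perfect Graph Theorem, two instances of this problem decide whether a graph is perfect. The best known running time for both tasks is $O(n^7)$ [Chiu, Lai and Lu STACS'23]. For \lng{}, where the cycle may have any length at least five, the best known running time on dense graphs is $O(n^4)$.

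We improve both bounds by polynomial factors:
\begin{itemize}
\item Odd holes can be detected, and perfect graphs recognized, in $O(n^{5.6})$ time by a Las Vegas algorithm. Without randomness or fast matrix multiplication, $O(n^6)$ time suffices.
\item Long holes can be detected, and weakly chordal graphs recognized, in $O(n^{3.64})$ time by a Las Vegas algorithm. This breaks the quartic bound for weakly chordal graphs, which dates from [Spinrad and Sritharan 1995].
\end{itemize}
Our starting point is the method of [Mathialagan, Vassilevska Williams and Xu ICALP'22] for listing lowest common ancestors, which identifies many set intersections at once from additive fingerprints computed by a matrix product. We use it to search many induced subgraphs of one graph in truly subquadratic time per subgraph. We then prove that $O(n^4)$ searches suffice for \odd{} and that $O(n^2)$ suffice for \lng{}.
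\end{abstract}

\section{Introduction}

A \emph{hole} in a graph is an induced cycle of length at least four. It is \emph{odd} if its length is odd, and \emph{long} if its length is at least five. A graph is \emph{perfect} if in each of its induced subgraphs the chromatic number equals the size of a largest clique.

Perfect graphs are central to graph theory and combinatorial optimization. They include bipartite, chordal and comparability graphs, and they admit polynomial time algorithms for coloring, maximum clique and maximum independent set~\cite{GLS81}. Chudnovsky, Robertson, Seymour and Thomas~\cite{CRST06} proved Berge's conjecture that a graph is perfect exactly when neither it nor its complement has an odd hole.

Chudnovsky, Cornu\'ejols, Liu, Seymour and Vu\v{s}kovi\'c~\cite{CCLSV05} gave the first polynomial time recognition algorithm for perfect graphs. It runs in $O(n^9)$ time and works with the graph and its complement together. Detecting an odd hole in the graph alone remained open until Chudnovsky, Scott, Seymour and Spirkl~\cite{CSSS20} solved it, also in $O(n^9)$ time. Lai, Lu and Thorup~\cite{LLT20} lowered both bounds to $O(n^8)$. Chiu, Lai and Lu~\cite{CLL23} then obtained $O(n^7)$, which to our knowledge is the best bound so far.

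A graph is \emph{weakly chordal} if neither it nor its complement has a long hole. Hayward~\cite{Hay85} introduced these graphs and proved that they are perfect. Spinrad~\cite{Spi91} recognized them in $O(n^{4.38})$ time using matrix multiplication, and Spinrad and Sritharan~\cite{SS95} did so in $O(n^4)$ time. For graphs with $m$ edges, $O(n+m^2)$ time algorithms were later found by Hayward, Spinrad and Sritharan~\cite{HSS00} and by Berry, Bordat and Heggernes~\cite{BBH00}. Nikolopoulos and Palios~\cite{NP07} achieved the same bound for detecting long holes. On dense graphs these bounds are still quartic.

Many hole detection algorithms follow one pattern. They guess a few vertices, delete a set determined by the guess, and search the induced subgraph that remains. A search takes $\Theta(n^2)$ time, which is needed just to read the subgraph. However, all the subgraphs come from the same graph, so it may be unnecessary to read each of them.

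A related situation arises for lowest common ancestors (LCAs) in a directed acyclic graph, where each of $n^2$ vertex pairs has its own set of common ancestors. Mathialagan, Vassilevska Williams and Xu~\cite{MVX22}, building on Kowaluk and Lingas~\cite{KL07}, avoid writing these sets down. They give each vertex a weight and take the total weight of a set as its fingerprint. One matrix product yields the fingerprints of all the intersections, and an intersection with a short description can be recognized from its fingerprint.

This leads to three questions.
\begin{enumerate}
\item Can fingerprints be used to search many induced subgraphs in less time than it takes to read them?
\item Can odd holes be detected, and perfect graphs recognized, in $O(n^{7-\varepsilon})$ time for some $\varepsilon>0$?
\item Can long holes be detected, and weakly chordal graphs recognized, in $O(n^{4-\varepsilon})$ time for some $\varepsilon>0$?
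\end{enumerate}
We answer all three in the affirmative.

\subsection{Our results}

Table~\ref{tab:results} compares our bounds with earlier ones. Our randomized algorithms are Las Vegas: the answer is always correct, and the time bound holds with high probability.

\begin{table}[ht]
\centering
\begin{tabular}{l|l|ll}
Problem & Previous bound & \multicolumn{2}{l}{This paper}\\
\hline
\odd{} & $O(n^7)$ \cite{CLL23} & $O(n^{5.6})$ & Theorem~\ref{thm:odd}\\
Perfect graph recognition & $O(n^7)$ \cite{CLL23} & $O(n^{5.6})$ & Theorem~\ref{thm:odd}\\
\lng{} & $O(n^4)$ \cite{NP07} & $O(n^{3.64})$ & Theorem~\ref{thm:long}\\
Weakly chordal graph recognition & $O(n^4)$ \cite{SS95} & $O(n^{3.64})$ & Theorem~\ref{thm:long}
\end{tabular}
\caption{Running times in terms of the number $n$ of vertices.}
\label{tab:results}
\end{table}

\paragraph{Searching many induced subgraphs.}
We show that breadth-first search can be run in $n^4$ given induced subgraphs of one graph in $O(n^{5.6})$ total time, and in $n^2$ of them in $O(n^{3.64})$ total time (Theorem~\ref{thm:batch}).

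The intersections that we fingerprint are the sets $N(v)\cap U$, where $U$ is the vertex set of a subgraph. From the fingerprints we recover the adjacency lists of all low degree vertices in all the subgraphs. Few levels of a search contain a high degree vertex, and these levels are expanded by matrix products shared among the searches.

\paragraph{Odd holes and perfect graphs.}
The following is our main result.

\begin{restatable}{theorem}{OddTheorem}\label{thm:odd}
\odd{} and perfect graph recognition can be solved in $O(n^{5.6})$ time by Las Vegas algorithms. They can also be solved deterministically in $O(n^6)$ time without fast matrix multiplication.
\end{restatable}

The step from $n^7$ to $n^6$ is structural, and the step below $n^6$ comes from Theorem~\ref{thm:batch}.

For the structural step we use the cleaning framework of~\cite{CCLSV05,CSSS20}. A shortest odd hole $C$ is easy to find once its \emph{major} vertices, those whose neighbors on $C$ are spread out, have been deleted. The algorithm of~\cite{CSSS20} guesses a major vertex $x$ that misses a longest possible stretch of $C$, and an edge of $C$ that dominates the major non-neighbors of $x$. It recovers the stretch from its ends and its midpoint by taking unions of shortest paths. Deleting the neighbors of the stretch then removes the remaining major vertices.

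We carry out this plan with only four guessed vertices and a constant number of searches per guess. The dominating edge is replaced by a single vertex (Lemma~\ref{lem:common}). The midpoint is not needed, because a suitable stretch shorter than half of $C$ always exists (Lemma~\ref{lem:half}). Finally, the rest of the hole is found with no further guess (Section~\ref{sec:close}).

\paragraph{Long holes and weakly chordal graphs.}
For long holes, the entire saving comes from sharing work among searches.

\begin{restatable}{theorem}{LongTheorem}\label{thm:long}
\lng{} and weakly chordal graph recognition can be solved in $O(n^{3.64})$ time by Las Vegas algorithms.
\end{restatable}

For another recent use of matrix multiplication in recognizing graph classes, see the work of Nogler, Totschnig and Vassilevska Williams~\cite{NTV26} on asteroidal triples.

\subsection{Paper Organization}
Section~\ref{sec:prelim} fixes notation and states the published results that we use. Section~\ref{sec:batch} gives the algorithms for many induced subgraphs. Section~\ref{sec:major} studies the major vertices of a shortest odd hole, and Section~\ref{sec:odd} combines the two to prove Theorem~\ref{thm:odd}. Section~\ref{sec:long} proves Theorem~\ref{thm:long}. Section~\ref{sec:open} lists some remaining questions.

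\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

All graphs are simple and undirected. Let $G=(V,E)$ and $n=|V|$. We write $N(v)$ for the set of neighbors of $v$, and put $N[v]=N(v)\cup\{v\}$ and $N[F]=\bigcup_{v\in F}N[v]$. The subgraph induced by $U$ is $G[U]$, and $G-U=G[V\setminus U]$. Distance in a graph $H$ is denoted by $\dist_H$ and may be infinite.

The length $|P|$ of a path or cycle $P$ is its number of edges. The set of interior vertices of a path $P$ is $P^*$. Two subgraphs are \emph{anticomplete} if they are disjoint and no edge joins them. A vertex is \emph{$X$-complete} if it is adjacent to every vertex of $X$.

We work on a word-RAM with $O(\log n)$ bit words. The product of an $n^a\times n^b$ matrix and an $n^b\times n^c$ matrix with $O(\log n)$ bit integer entries takes $n^{\omega(a,b,c)+o(1)}$ time, and $\omega=\omega(1,1,1)<2.38$. The function $\omega(a,b,c)$ is symmetric, monotone and convex~\cite{LR83}. We use the following bounds of Le Gall and Urrutia~\cite{LU18}:
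\begin{equation}\label{eq:mm}
\omega(1,0.4,1)<2.011,\quad \omega(1,0.5,1)<2.045,\quad
\omega(1,2,1)<3.252,\quad \omega(1,4,1)<5.172.
\end{equation}
Our results do not depend on more recent bounds such as~\cite{Uzn26}, which can be substituted into~\eqref{eq:tau} below.

\subsection{Hole Detection Problems}

\begin{definition}[\odd{}]
Decide whether $G$ has an induced cycle of odd length at least five.
\end{definition}

\begin{definition}[\lng{}]
Decide whether $G$ has an induced cycle of length at least five.
\end{definition}

A \emph{pyramid} is an induced subgraph formed by a triangle $b_1b_2b_3$, a further vertex $a$, and induced paths $P_1,P_2,P_3$, where $P_i$ joins $a$ to $b_i$. The paths share only $a$, and at most one of them has length one. For $i\ne j$, the only edge between $P_i-a$ and $P_j-a$ is $b_ib_j$.

A \emph{jewel} consists of an induced path $v_1v_2v_3v_4$, a fifth vertex $v_5$ adjacent to $v_1$ and $v_4$, and an induced path $P$ from $v_1$ to $v_4$ such that $v_2,v_3,v_5$ have no neighbors in $P^*$.

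Given a hole $C$, a vertex outside $C$ is \emph{major} for $C$ if its neighbors on $C$ are not contained in any three-vertex subpath of $C$.

\subsection{Known Results}

\begin{fact}[\cite{CRST06}]\label{fact:spgt}
A graph is perfect if and only if neither it nor its complement has an odd hole.
\end{fact}

\begin{fact}[\cite{CCLSV05}]\label{fact:contains}
A graph that contains a pyramid or a jewel has an odd hole.
\end{fact}

\begin{fact}[\cite{LLT20}]\label{fact:pyramid}
Whether a graph contains a pyramid can be decided deterministically in $O(n^5\log^2 n)$ time, without fast matrix multiplication.
\end{fact}

\begin{fact}[{\cite[Theorem 4.1]{CCLSV05}}]\label{fact:clean}
Let $H$ contain no pyramid and no jewel, and let $C$ be a shortest odd hole of $H$ with no major vertex. Let $u,v$ be distinct nonadjacent vertices of $C$, and let $L,R$ be the two paths of $C$ between them, with $|L|<|R|$. Then $L$ is a shortest $u$--$v$ path in $H$. Moreover, for every shortest $u$--$v$ path $P$ in $H$, the union $P\cup R$ is a shortest odd hole of $H$.
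\end{fact}

\section{Algorithms for Many Induced Subgraphs}\label{sec:batch}

Fix a constant integer $\kappa\ge1$. In this section the input is one graph $G$ and $O(n^\kappa)$ sets $U_i\subseteq V$. Define
\begin{equation}\label{eq:tau}
\tau(\kappa)=\inf_{0<\gamma<1}\max\bigl\{\gamma+\omega(\kappa,1-\gamma,1),\ \ 1-\gamma+\omega(\kappa,1,1)\bigr\}.
\end{equation}
Splitting the rows of the first matrix into groups of $n$ gives $\omega(\kappa,\beta,1)\le\kappa-1+\omega(1,\beta,1)$. By~\eqref{eq:mm} and convexity, $\omega(1,0.42,1)<2.018$. Taking $\gamma=0.58$ for $\kappa=4$ and $\gamma=0.62$ for $\kappa=2$, we get
\begin{equation}\label{eq:numbers}
\tau(4)\le\max\{5.598,\,5.592\}<5.6,\qquad
\tau(2)\le\max\{3.631,\,3.632\}<3.64.
\end{equation}

We begin by listing the small neighborhoods. We compute fingerprints of intersections as in~\cite{MVX22}. Here the sets to be recognized are singletons, so fixed weights suffice and the randomness is used to produce the singletons. Isolating witnesses by sampling is a standard device~\cite{AGMN92,Sei95}; see~\cite{GKL09} for the case of several witnesses.

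\begin{lemma}\label{lem:list}
Let $0<\gamma<1$ and $k=\lceil n^\gamma\rceil$. In $n^{\gamma+\omega(\kappa,1-\gamma,1)+o(1)}$ time, a Las Vegas algorithm can compute $|N(v)\cap U_i|$ for all $i$ and $v$, and list $N(v)\cap U_i$ whenever its size is at most $k$.
\end{lemma}

\begin{proof}
Identify $V$ with $\{0,\dots,n-1\}$. Give $w$ the weight $f(w)=n^2+w$, and let $f(S)=\sum_{w\in S}f(w)$. Then $|S|=\lfloor f(S)/n^2\rfloor$. If $|S|=1$, the element of $S$ is $f(S)-n^2$.

In one trial, we permute $V$ at random and cut it into at most $2k$ blocks of size at most $\lceil n/(2k)\rceil$. For a block $B$, form a matrix $X$ whose entry $X[i,w]$, for $w\in B$, is $f(w)$ if $w\in U_i$ and $0$ otherwise. Let $A_B$ consist of the rows of the adjacency matrix indexed by $B$. Then
\[
(XA_B)[i,v]=f\bigl(N(v)\cap U_i\cap B\bigr).
\]
The products for all blocks take $n^{\gamma+\omega(\kappa,1-\gamma,1)+o(1)}$ time. They give the size of every set $N(v)\cap U_i$, and they reveal each element of this set that shares its block with no other element of the set.

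Suppose that $|N(v)\cap U_i|\le k$, and fix $w\in N(v)\cap U_i$. Any other given vertex lies in the block of $w$ with probability at most
\[
\frac{\lceil n/(2k)\rceil-1}{n-1}\le\frac1{2k}.
\]
Thus a trial reveals $w$ with probability at least $1/2$. We repeat until every required list has reached its known size. By a union bound, $O(\log n)$ trials suffice with high probability.
\end{proof}

The next theorem provides the three operations used in the rest of the paper. Its proof uses the observation, familiar from Aingworth, Chekuri, Indyk and Motwani~\cite{ACIM99}, that high degree vertices are scarce along shortest paths. Part~(c) is the usual method of locating a block and then scanning it~\cite{Mat91,CKL07,MVX22}.

\begin{theorem}\label{thm:batch}
Each of the following tasks can be performed for all $i$ in $n^{\tau(\kappa)+o(1)}$ total time by a Las Vegas algorithm.
\begin{enumerate}
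\item[(a)] Given $r_i\in U_i$, compute the distances from $r_i$ in $G[U_i]$.
\item[(b)] Compute the connected components of $G[U_i]$.
\item[(c)] Given $O(\log n)$ bit integer labels $\lambda_i(w)$ for $w\in U_i$, compute $\min\{\lambda_i(w):w\in N(v)\cap U_i\}$ for every $v\in V$. The minimum of the empty set is $\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $\gamma$ and let $k=\lceil n^\gamma\rceil$. In a \emph{round}, each instance $i$ submits a set $S_i\subseteq V$ and learns which vertices have a neighbor in $S_i$. To perform a round, we multiply the matrix whose rows are the indicator vectors of the $S_i$ by the adjacency matrix. This takes $n^{\omega(\kappa,1,1)+o(1)}$ time.

For (a) and (b), first apply Lemma~\ref{lem:list}. Each instance then runs breadth-first search in $G[U_i]$, one level at a time. For (b), it restarts at an unvisited vertex whenever it finishes a component.

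Call a level \emph{heavy} if it contains a vertex with more than $k$ neighbors in $U_i$. Any other level is expanded using the lists, at a total cost of $O(nk)$ per instance. On reaching a heavy level, an instance pauses. When all instances have paused or finished, we perform a round in which each paused instance submits its current level. Its next level consists of the reported vertices that are in $U_i$ and have not been visited.

A heavy level and the two levels next to it together contain more than $k$ vertices. Each vertex is counted for at most three levels, so an instance has at most $3n/k$ heavy levels over all components. Hence there are at most $3n/k$ rounds.

For (c), sort each $U_i$ by label and cut it into consecutive groups of $k$ vertices, the last possibly smaller. In round $j$, each instance submits its $j$th group. After $\lceil n/k\rceil$ rounds we know, for all $i$ and $v$, the first group that contains a neighbor of $v$, if there is one. Scanning this group gives the answer in $O(k)$ time.

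In all cases the rounds take $n^{1-\gamma+\omega(\kappa,1,1)+o(1)}$ time. Since $\omega(\kappa,1-\gamma,1)\ge\kappa+1$, all other work takes $n^{\gamma+\omega(\kappa,1-\gamma,1)+o(1)}$ time. Optimizing over $\gamma$ proves the theorem.
\end{proof}

\section{Major Vertices of a Shortest Odd Hole}\label{sec:major}

Throughout this section, $G$ has no pyramid, no jewel and no hole of length five. We fix a shortest odd hole $C$ of $G$, and write $|C|=2h+1$, so that $h\ge3$.

The neighbors of a major vertex $x$ cut $C$ into edge-disjoint paths. Those of length one are the \emph{$x$-edges}, and the others are the \emph{$x$-gaps}. A \emph{gap} is an $x$-gap for some major vertex $x$.

\subsection{Common Neighbors}

The first three lemmas follow the parity analysis of major vertices in~\cite{CCLSV05,CSSS20}. We prove them in the form that we need.

\begin{lemma}\label{lem:basic}
Let $x$ be major. Every $x$-gap has even length, and the number of $x$-edges is odd. Moreover, $x$ has at least four neighbors on $C$, and if it has exactly four then they are not consecutive.
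\end{lemma}

\begin{proof}
Since $x$ is major, an $x$-gap has length at most $|C|-3$. Together with $x$ it forms a hole shorter than $C$, so its length is even. As $|C|$ is odd, the number of $x$-edges is odd.

If $x$ had only two neighbors on $C$, they would be adjacent and $x$ would not be major. If it had three, there would be exactly one $x$-edge, and $C$ and $x$ would form a pyramid. If it had exactly four and they were consecutive, $C$ and $x$ would form a jewel with $v_5=x$.
\end{proof}

Let $x,y$ be distinct major vertices. An \emph{$(x,y)$-link} is a subpath $P$ of $C$ such that one end is the only neighbor of $x$ on $P$ and the other end is the only neighbor of $y$ on $P$. A common neighbor of $x$ and $y$ on $C$ counts as a link of length zero.

\begin{lemma}\label{lem:links}
If $x$ and $y$ are distinct nonadjacent major vertices, then every $(x,y)$-link has even length.
\end{lemma}

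\begin{proof}
We first show that links come in pairs.

\begin{claim}\label{claim:pair}
For every link there is a link of the same parity that is anticomplete to it.
\end{claim}

\begin{proof}
Delete from $C$ the given link and its neighbors on $C$. This removes at most three neighbors of $x$ and at most three of $y$. By Lemma~\ref{lem:basic}, the remaining path contains a neighbor of each. Its shortest subpath with this property is a link, and it is anticomplete to the given one.

It remains to show that an odd link $P$ cannot be anticomplete to an even link $Q$. Otherwise $x,P,y,Q$ form an odd hole of length $|P|+|Q|+4\le|C|$. Equality must hold, so $C$ consists of $P$, $Q$ and two vertices $s,s'$ that separate them. As $x$ has at least four neighbors on $C$, these are exactly $s$, $s'$, one end of $P$ and one end of $Q$. If $|Q|>0$, there are exactly two $x$-edges. If $|Q|=0$, the four neighbors are consecutive. Both outcomes contradict Lemma~\ref{lem:basic}.
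\end{proof}

Suppose first that all links are odd. Then $x$ and $y$ have no common neighbor on $C$. Their neighbors cut $C$ into gaps, links, all the $x$-edges and all the $y$-edges. The number of links is even, because they mark the changes between neighbors of $x$ and neighbors of $y$ around $C$. By Lemma~\ref{lem:basic}, $|C|$ is then even, a contradiction.

Now suppose that links of both parities exist. Claim~\ref{claim:pair} gives anticomplete odd links $P,P'$ and anticomplete even links $Q,Q'$. By its proof, neither $Q$ nor $Q'$ is anticomplete to $P$ or to $P'$. Thus the vertices of $P,Q,P'$ induce a connected subgraph of $C$, and so $Q$ contains one of the two components of $C-V(P)-V(P')$. The same holds for $Q'$, which must contain the other component. Hence the four links cover $V(C)$.

Each of them contains exactly one neighbor of $x$. Since $x$ has at least four neighbors on $C$, none of these lies in two of the links. The same holds for $y$. If two of the links met, an end of one would lie in the other, and every end is a neighbor of $x$ or $y$. So the four links partition $V(C)$. Two of them have an even number of vertices and two have an odd number, which again makes $|C|$ even.
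\end{proof}

The next statement is of the type of the Roussel--Rubio lemma~\cite{RR01}. The use of inclusion--exclusion comes from the proof of that lemma in~\cite{MT06}.

\begin{lemma}\label{lem:stable}
If $X$ is a nonempty independent set of major vertices, then some edge of $C$ has both ends $X$-complete.
\end{lemma}

\begin{proof}
Let $E_y$ be the set of $y$-edges. For a nonempty $X'\subseteq X$, cut $C$ at all vertices that have a neighbor in $X'$, and consider one of the resulting paths. If some $y\in X'$ is adjacent to both its ends, it is a $y$-edge or a $y$-gap. Otherwise it is a link of two vertices of $X'$. By Lemmas~\ref{lem:basic} and~\ref{lem:links}, the paths of odd length are exactly the edges in $\bigcup_{y\in X'}E_y$. This union therefore has odd size. It follows that
\[
\Bigl|\bigcap_{y\in X}E_y\Bigr|
=\sum_{\emptyset\ne X'\subseteq X}(-1)^{|X'|+1}\Bigl|\bigcup_{y\in X'}E_y\Bigr|
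\equiv 2^{|X|}-1\equiv1\pmod 2.\qedhere
\]
\end{proof}

It is shown in~\cite{CSSS20} that the two ends of some edge of $C$ together dominate a major vertex and all its major non-neighbors. We need domination by a single vertex. We use their argument with a hole of length five, and carry a parity condition through the induction.

\begin{lemma}\label{lem:common}
Let $x$ be a major vertex that has a gap. There are two distinct vertices of $C$, each of which is adjacent to $x$ and to every major vertex outside $N[x]$.
\end{lemma}

\begin{proof}
The neighbors of $x$ on $C$ induce a disjoint union of paths, which we call \emph{runs}. Color each run properly with two colors. Let $X$ consist of $x$ and any set of major vertices outside $N[x]$. We prove by induction on $|X|$ that some run contains two $X$-complete vertices of different colors.

If $X$ is independent, this follows from Lemma~\ref{lem:stable}. Otherwise there are adjacent $y_1,y_2\in X\setminus\{x\}$. Let $T_i$ be the set of vertices of $C$ that are $(X\setminus\{y_i\})$-complete and not adjacent to $y_i$. The sets $T_1,T_2$ are disjoint. Every $a_1\in T_1$ is adjacent to every $a_2\in T_2$, since otherwise $x,a_1,y_2,y_1,a_2$ would form a hole of length five.

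For $i=1,2$, induction gives $(X\setminus\{y_i\})$-complete vertices $a_i,b_i$ of different colors in one run. We are done if both are adjacent to $y_i$, so we may assume that $a_1\in T_1$ and $a_2\in T_2$. Then $a_1$ and $a_2$ are adjacent. They have different colors, and all of $a_1,b_1,a_2,b_2$ lie in the same run.

Now $b_1$ has the color of $a_2$, so it is not adjacent to $a_2$ and cannot lie in $T_1$. Hence $b_1$ is $X$-complete. By symmetry so is $b_2$, which has the color of $a_1$. Thus $b_1,b_2$ is the required pair.
\end{proof}

\subsection{Gaps Longer than Half the Hole}

Fact~\ref{fact:clean} lets us recover a subpath of $C$ from its ends only if its length is at most $h$. We show that if some gap is longer than this, then an initial part of a suitable gap can be used in its place. Number the vertices of $C$ in order by integers modulo $2h+1$. For $a\le b\le a+2h$, let $[a,b]$ be the path $a,a+1,\dots,b$.

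\begin{lemma}\label{lem:half}
Suppose that some gap has length at least $h+1$. Then there are a major vertex $x$ and a vertex $p$ of $C$ such that $x$ has no neighbor in $[p+1,p+h]$, while every major vertex has a neighbor in $[p,p+h-1]$.
\end{lemma}

\begin{proof}
If a major vertex $x$ has a gap of length at least $h+1$, call the other path of $C$ between the ends of this gap the \emph{span} of $x$. It contains all neighbors of $x$ on $C$, and both its ends are neighbors of $x$. Its length is odd and lies between $3$ and $h$.

\begin{claim}\label{claim:spans}
Any two spans share a vertex.
\end{claim}

\begin{proof}
Suppose that the spans of $x$ and $y$ are disjoint. The remaining edges of $C$ form two $(x,y)$-links of positive length. Their total length is odd, so one is odd and the other, say $Q$, is even. By Lemma~\ref{lem:links}, $x$ and $y$ are adjacent. Then $x,Q,y$ form an odd hole of length $|Q|+3$. Since $|Q|\le|C|-7$, this contradicts the choice of $C$.
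\end{proof}

Assume that the lemma is false. Let $[l,p]$ be the span of a major vertex $x$. Then $x$ has no neighbor in $[p+1,p+h]$, so some major vertex has no neighbor in $[p,p+h-1]$. That vertex has a gap containing $[p-1,p+h]$. We conclude that
\begin{equation}\label{eq:shift}
\text{for every span $[l,p]$, some span is contained in $[p-h-1,p-1]$.}
\end{equation}

Start from an arbitrary span $S_0=[l,p_0]$ and apply~\eqref{eq:shift} repeatedly, without reducing the indices modulo $2h+1$. This gives spans $S_1,S_2,\dots$ with last vertices $p_0>p_1>p_2>\cdots$, where $S_{i+1}\subseteq[p_i-h-1,p_i-1]$. Let $i$ be the last index with $p_i\ge l$. Then $S_{i+1}$ is contained in $[l-h-1,l-1]$, which on $C$ is the path $[l+h,l+2h]$. By Claim~\ref{claim:spans} it meets $S_0$, and so $p_0=l+h$.

Thus every span has length exactly $h$. Now~\eqref{eq:shift} says that shifting a span by $-1$ gives a span. Hence every subpath of $C$ of length $h$ is a span.

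Choose major vertices $x,y,z$ with spans $[0,h]$, $[h-1,2h-1]$ and $[h+2,2h+2]$, respectively. If $x$ and $y$ were adjacent, they would form a hole of length five with the path $[2h-1,2h+1]$. If $x$ and $z$ were adjacent, they would form one with $[h,h+2]$. So $y,z\notin N[x]$, and Lemma~\ref{lem:common} gives a common neighbor of $x,y,z$ on $C$. However, the span of $x$ meets that of $y$ in $\{h-1,h\}$ and that of $z$ in $\{0,1\}$. These sets are disjoint because $h\ge3$, a contradiction.
\end{proof}

\section{Algorithms for \odd{}}\label{sec:odd}

The algorithm builds $O(n^4)$ candidates for one part of an odd hole and tries to complete each of them. We describe the completion first.

\subsection{Closing a Hole}\label{sec:close}

\begin{definition}
A \emph{frame} is a tuple $(u,v,F,d)$ in which $u,v$ are distinct nonadjacent vertices and $F\subseteq V\setminus\{u,v\}$ contains the interior of an induced $u$--$v$ path of length $d$.
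\end{definition}

Given a frame, define
\[
W=V\setminus\bigl(N[F]\cup(N(u)\cap N(v))\bigr),\qquad
H_1=G[W\cup\{u,v\}],\qquad
H_2=G[(W\setminus N(u))\cup\{v\}].
\]
Note that $u,v\notin W$. For $e\in W\cap N(u)$, let $\ell(e)$ be the minimum of $\dist_{H_2}(v,w)$ over the neighbors $w$ of $e$ in $H_2$. The frame \emph{succeeds} if it passes at least one of the following tests.
\begin{description}
\item[Test 1.] The number $d$ is even, and $H_1$ has an edge $ab$ with
\[
\dist_{H_1}(u,a)<\dist_{H_1}(v,a)\quad\text{and}\quad
\dist_{H_1}(v,b)<\dist_{H_1}(u,b).
\]
\item[Test 2.] For some $e\in W\cap N(u)$, the number $d+\ell(e)$ is finite and odd.
\end{description}

\begin{lemma}\label{lem:sound}
If a frame of a graph $G$ succeeds, then $G$ has an odd hole.
\end{lemma}

\begin{proof}
The sets $F$ and $W$ are anticomplete. So it suffices to find an induced $u$--$v$ path $Q$ with $Q^*\subseteq W$ and $d+|Q|$ odd.

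Suppose that Test 1 is passed, and write $\dist$ for $\dist_{H_1}$. For any edge $ab$ as in the test, all four distances are finite, and
\[
\dist(v,a)\le\dist(v,b)+1\le\dist(u,b)\le\dist(u,a)+1\le\dist(v,a).
\]
Hence $\dist(u,a)=\dist(v,b)=j$ and $\dist(v,a)=\dist(u,b)=j+1$ for some $j$. Choose the edge with $j$ minimum, and take shortest paths $u=a_0,\dots,a_j=a$ and $v=b_0,\dots,b_j=b$.

The triangle inequality gives $\dist(v,a_i)\ge i+1$ and $\dist(u,b_i)\ge i+1$ for all $i$. Thus every $a_i$ is strictly closer to $u$ than to $v$, and every $b_i$ is strictly closer to $v$ than to $u$. In particular, the two paths are disjoint. Any edge $a_ib_{i'}$ satisfies the condition of the test, so $i=i'$, and then $i=j$ by minimality. The two paths and the edge $ab$ therefore form an induced path $Q$ of odd length $2j+1$, while $d$ is even.

Suppose that Test 2 is passed. Take a shortest path in $H_2$ from $v$ to the set of neighbors of $e$, and append $e$ and then $u$. The vertex $e$ is adjacent only to the last vertex of this shortest path, and $u$ has no neighbor in $H_2$. So we obtain an induced path $Q$ of length $\ell(e)+2$.
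\end{proof}

\begin{lemma}\label{lem:complete}
Let $G$, $C$ and $h$ be as in Section~\ref{sec:major}. Let $(u,v,F,d)$ be a frame with $u,v\in V(C)$, and let $L,R$ be the two paths of $C$ between $u$ and $v$. Suppose that $|L|=d\le h$, that $L^*\subseteq F$, and that $N[F]\cap R^*=\emptyset$. Then the frame succeeds in each of the following cases.
\begin{enumerate}
\item[(a)] The number $d$ is even, and every major vertex has a neighbor in $L^*$ or is adjacent to both $u$ and $v$.
\item[(b)] We have $d=h$, and every major vertex has a neighbor in $L^*$ or is adjacent to $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $|R|\ge4$, no vertex of $R^*$ is adjacent to both $u$ and $v$. Thus $R^*\subseteq W$. Let $G'$ be obtained from $G$ by deleting all major vertices. By Fact~\ref{fact:clean}, every subpath of $C$ of length at most $h$ is a shortest path in $G'$.

In case (a), $H_1$ is an induced subgraph of $G'$ that contains $R$. Write $|R|=2j+1$. Since $d\ge2$, we have $j+1\le h$. Let $ab$ be the middle edge of $R$, with $a$ on the side of $u$. The subpaths of $R$ from $u$ or $v$ to $a$ or $b$ are then shortest paths in $H_1$. So $a$ is at distance $j$ from $u$ and $j+1$ from $v$, and the reverse holds for $b$. Test 1 is passed.

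In case (b), $|R|=h+1$. Let $e$ be the neighbor of $u$ on $R$. The path $R-\{u,e\}$ lies in $H_2$, so $\ell(e)\le h-1$. Both $H_2$ and $e$ lie in $G'$, where the distance from $v$ to $e$ is $h$. Hence $\ell(e)=h-1$ and $d+\ell(e)=2h-1$. Test 2 is passed.
\end{proof}

\subsection{Four Guesses Suffice}

We use two kinds of frames.
\begin{itemize}
\item For each induced path $upv$, we take the frame $(u,v,\{p\},2)$.
\item For each $(x,c,u,v)\in V^4$ with $u,v$ distinct and nonadjacent, let
\[
Y=V\setminus\bigl(N[x]\cup N[c]\cup(N(u)\cap N(v))\bigr),\qquad H_0=G[Y\cup\{u,v\}].
\]
If $d=\dist_{H_0}(u,v)$ is finite, we take the frame $(u,v,F,d)$, where $F$ is the union of the interiors of all shortest $u$--$v$ paths in $H_0$. The choice $c=x$ is allowed.
\end{itemize}

\begin{lemma}\label{lem:four}
Let $G$ have no pyramid, no jewel and no hole of length five. Then $G$ has an odd hole if and only if one of these frames succeeds.
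\end{lemma}

\begin{proof}
One direction is Lemma~\ref{lem:sound}. For the other, let $C$ be a shortest odd hole, of length $2h+1$.

\begin{claim}\label{claim:frame}
Let $u,v\in V(C)$, and let $L,R$ be the two paths of $C$ between them, with $3\le|L|\le h$. Suppose that $N[x]\cup N[c]$ is disjoint from $L^*$, and that every major vertex lies in $N[x]\cup N[c]\cup(N(u)\cap N(v))$. Then $(x,c,u,v)$ defines a frame with $d=|L|$, $L^*\subseteq F$ and $N[F]\cap R^*=\emptyset$.
\end{claim}

\begin{proof}
As $|L|\ge3$, no vertex of $L^*$ is adjacent to both $u$ and $v$. So $H_0$ contains $L$. It is also an induced subgraph of the graph $G'$ obtained by deleting the major vertices. Apply Fact~\ref{fact:clean} to $G'$. Since $L$ is shortest in $G'$, it is shortest in $H_0$, which gives $d=|L|$ and $L^*\subseteq F$. Every shortest $u$--$v$ path $P$ in $H_0$ is then shortest in $G'$. Thus $P\cup R$ is a hole, and $P^*$ is anticomplete to $R^*$.
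\end{proof}

All gaps have even length, so one of the following cases applies.

\paragraph{Case 1: no gap has length greater than two.}
This includes the case that there are no major vertices. Let $u,p,v$ be consecutive on $C$. A major vertex that is not adjacent to $p$ is adjacent to both $u$ and $v$. So $(u,v,\{p\},2)$ succeeds by Lemma~\ref{lem:complete}(a).

\paragraph{Case 2: a longest gap has length between $4$ and $h$.}
Let $L$ be a longest gap, say an $x$-gap with ends $u,v$. Every major vertex has a neighbor in $L^*$ or is adjacent to both $u$ and $v$, since otherwise it would have a gap that properly contains $L$.

Consider the two vertices given by Lemma~\ref{lem:common} for $x$. They are neighbors of $x$, so neither lies in $L^*$. If one of them lies outside $L$, call it $c$. Then $N[c]$ is disjoint from $L^*$, and every major vertex lies in $N[x]\cup N[c]$. Otherwise the two vertices are $u$ and $v$. Then every major vertex lies in $N[x]\cup(N(u)\cap N(v))$, and we put $c=x$. In both situations Claim~\ref{claim:frame} applies, and the frame succeeds by Lemma~\ref{lem:complete}(a).

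\paragraph{Case 3: some gap has length at least $h+1$.}
Take $x$ and $p$ from Lemma~\ref{lem:half}, and put $u=p$, $v=p+h$ and $L=[p,p+h]$. Of the two vertices given by Lemma~\ref{lem:common} for $x$, let $c$ be one that differs from $p$. Every major vertex lies in $N[x]\cup N[c]$.

Since $c$ is a neighbor of $x$, it lies in $[p+h+1,p+2h]$. Hence neither $N[x]$ nor $N[c]$ meets $L^*$, and Claim~\ref{claim:frame} applies. By Lemma~\ref{lem:half}, every major vertex has a neighbor in $L^*$ or is adjacent to $u$. The frame succeeds by Lemma~\ref{lem:complete}(b).
\end{proof}

\subsection{The Running Time}

We can now prove the main theorem.

\OddTheorem*

\begin{proof}
By Fact~\ref{fact:spgt}, it is enough to solve \odd{}.

We first look for a hole of length five by brute force in $O(n^5)$ time, and for a pyramid using Fact~\ref{fact:pyramid}.

If neither exists, we look for a jewel. For each edge $v_2v_3$ and each further vertex $v_5$, compute the components of $G-N[\{v_2,v_3,v_5\}]$. Form the Boolean matrix that records which vertices have a neighbor in which components. Its product with its transpose tells us, for every pair $v_1,v_4$, whether both have a neighbor in a common component. The remaining conditions on $v_1,\dots,v_5$ take constant time per pair. This finds a jewel if there is one, in $n^{3+\omega+o(1)}\le O(n^{5.38})$ time. (The path $P$ of a jewel cannot be $v_1v_5v_4$, as there is no hole of length five.)

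If any of the three structures is found, then $G$ has an odd hole by Fact~\ref{fact:contains}. Otherwise, by Lemma~\ref{lem:four}, it remains to build and test the $O(n^4)$ frames. We perform each of the following steps for all of them together, using Theorem~\ref{thm:batch} with $\kappa=4$.
\begin{enumerate}
\item For the second kind of frame, compute the distances from $u$ and from $v$ in $H_0$ by operation~(a). This gives $d$. The set $F$ consists of the vertices other than $u,v$ whose two distances add up to $d$.
\item Compute $N[F]$ by operation~(c), with all labels on $F$ equal to zero. This gives the vertex sets of $H_1$ and $H_2$.
\item Compute the distances from $u$ and from $v$ in $H_1$. Apply operation~(c), with zero labels, to the vertices that are strictly closer to $v$. Check whether some vertex strictly closer to $u$ has a neighbor among them. This decides Test 1.
\item Compute the distances from $v$ in $H_2$. Apply operation~(c) to the reachable vertices, labeled by their distances. This gives all values $\ell(e)$ and decides Test 2.
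\end{enumerate}
Theorem~\ref{thm:batch} is applied a constant number of times, and all other work takes $O(n)$ time per tuple. By~\eqref{eq:numbers}, the total time is $O(n^{5.6})$.

For the deterministic bound, carry out the four steps for each tuple separately in $O(n^2)$ time, and use cubic matrix multiplication in the jewel test. The total is then $O(n^6)$.
\end{proof}

\section{\lng{}}\label{sec:long}

Nikolopoulos and Palios~\cite{NP07} detect long holes by moving from a three-vertex path $abc$ to $bcd$ whenever $abcd$ is an induced path, and looking for a cycle of such moves. There can be $\Theta(n^4)$ moves. We give an explicit function that decreases along every move when there is no long hole. It can be computed and checked without listing the moves.

For an edge $ab$ and a vertex $c$, let $\varphi(a,b,c)$ be the number of vertices in a largest component of $G-N[\{a,b\}]$ that contains a neighbor of $c$. Put $\varphi(a,b,c)=0$ if there is no such component.

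\begin{lemma}\label{lem:potential}
A graph has no long hole if and only if $\varphi(a,b,c)>\varphi(b,c,d)$ for every induced path $abcd$.
\end{lemma}

\begin{proof}
Any four consecutive vertices of a long hole form an induced path. Since $\varphi$ cannot strictly decrease all the way around the hole, the condition fails if a long hole exists.

Now suppose that there is no long hole, and let $abcd$ be an induced path. Let $K$ be the vertex set of a component that attains $\varphi(b,c,d)$, or let $K=\emptyset$ if this value is zero. If $a$ had a neighbor in $K$, a shortest $a$--$d$ path with interior in $K$ would form a long hole with $b$ and $c$. So $K\cup\{d\}$ is disjoint from $N[\{a,b\}]$. This set is connected and contains the neighbor $d$ of $c$. Therefore $\varphi(a,b,c)\ge|K|+1>\varphi(b,c,d)$.
\end{proof}

\LongTheorem*

\begin{proof}
We use Theorem~\ref{thm:batch} with $\kappa=2$, with one instance for each ordered pair of adjacent vertices.

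For each such pair $(a,b)$, compute the components of $G-N[\{a,b\}]$ by operation~(b). Label each of their vertices by the negative of the size of its component. Operation~(c) then gives $\varphi(a,b,c)$ for all $c$. We store these $O(n^3)$ values.

Next, for each ordered adjacent pair $(b,c)$, take the set $N(b)\setminus N[c]$ and label each of its vertices $a$ by $\varphi(a,b,c)$. Apply operation~(c) in the complement of $G$. For every $d\in N(c)\setminus N[b]$, this gives the minimum of $\varphi(a,b,c)$ over all $a$ for which $abcd$ is an induced path. By Lemma~\ref{lem:potential}, $G$ has a long hole exactly when one of these minima is at most the corresponding value $\varphi(b,c,d)$.

By~\eqref{eq:numbers}, the total time is $O(n^{3.64})$. Running the algorithm on $G$ and on its complement decides whether $G$ is weakly chordal.
\end{proof}

\section{Open problems}\label{sec:open}

We have no matching lower bounds, and several questions remain.
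\begin{enumerate}
\item Can perfect graphs be recognized in $n^{5+o(1)}$ time? Formula~\eqref{eq:tau} gives $\tau(4)\ge5.5$ however fast matrices are multiplied. Further progress of this size needs fewer guesses or a better way to run deep searches.
\item Can \lng{} be solved in truly subcubic time? Our algorithm stores a table of cubic size.
\item Can the searches be shared in the same way in algorithms for even holes, thetas and pyramids? The algorithms of~\cite{LLT20} solve many instances of the three-in-a-tree problem, which our three operations do not appear to cover.
\end{enumerate}

\end{document}
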